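# Speed, fluctuations and ancestry of the noisy Fisher–KPP front

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Brunet–Derrida–Mueller–Munier conjecture on the speed of the Fisher–KPP equation with small Wright–Fisher noise, and we identify the next term of the expansion. We also prove that, on the time scale $|\log\varepsilon|^3$, the position of the stationary front converges to the predicted Lévy process. Jointly with it, the frequencies of neutral markers at the front converge to the Fleming–Viot process dual to the Bolthausen–Sznitman coalescent.

## 1. Introduction

### 1.1 The problem

Let $\dot W$ be space-time white noise and consider
$$\partial_tu=\partial_x^2u+u(1-u)+\varepsilon\sqrt{u(1-u)}\,\dot W .\tag{1}$$
Where $u$ is small, it behaves like the density of a supercritical super-Brownian motion, whose deterministic travelling waves were classified by Kyprianou, Liu, Murillo-Salas and Ren [13]. Saturation at $u=1$ produces a random travelling wave. Equation (1) is the standard model of a pulled front in a finite population.

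An *interface* is a continuous function $u:\mathbb R\to[0,1]$ equal to $1$ near $-\infty$ and to $0$ near $+\infty$. Put $R(u)=\sup\{x:u(x)>0\}$. Solutions of (1) are unique in law [17]. Mueller and Sowers [16] proved the following for small $\varepsilon$.

* A solution started from an interface remains one, with edges that are locally bounded in time.
* Almost surely $R(u_t)/t\to v_\varepsilon$, a constant depending only on $\varepsilon$.
* There is a random initial interface for which $u_t(R(u_t)+\cdot)$ is stationary. We call this solution the *stationary wave*.

Comparison of $\mathbb Eu$ with the deterministic equation gives $v_\varepsilon\le2$ (see [15]). We use no other result about (1).

Write $\Lambda=\log\varepsilon^{-2}$. Brunet and Derrida [5] predicted that $2-v_\varepsilon\sim\pi^2/\Lambda^2$. Brunet, Derrida, Mueller and Munier [6, 7] then made three finer predictions.

1. The speed satisfies $v_\varepsilon-2+\pi^2/\Lambda^2\sim6\pi^2\Lambda^{-3}\log\Lambda$.
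2. The front fluctuates on the time scale $\Lambda^3$, with $n$th cumulant $2\pi^2n!\,\zeta(n)\Lambda^{-3}$ per unit time for $n\ge2$.
3. On this time scale the genealogy is the Bolthausen–Sznitman coalescent.

### 1.2 Previous results

After a lower bound by Conlon and Doering [8], Mueller, Mytnik and Quastel [15] proved
$$-C\,\frac{\log\Lambda}{\Lambda^3}\le v_\varepsilon-2+\frac{\pi^2}{\Lambda^2}\le8\pi^2\,\frac{\log\Lambda}{\Lambda^3}.$$
To my knowledge this is the best previous result for (1). It leaves open even the sign of the correction.

For branching random walk with selection, Bérard and Gouéré [1] obtained the first correction to the speed. Analogues of predictions 2 and 3 are known for other models. Berestycki, Berestycki and Schweinsberg [3] found the Bolthausen–Sznitman coalescent in branching Brownian motion with absorption. Maillard [14] obtained the Lévy limit for $N$-particle branching Brownian motion from specially prepared initial data. His result concerns times of order $\log^3N$ and does not determine the asymptotic speed.

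### 1.3 Results

Let $U$ be the critical deterministic wave:
$$U''+2U'+U(1-U)=0,\qquad U(-\infty)=1,\quad U(\infty)=0.$$
We choose its translate so that $U(x)=(x+b+o(1))e^{-x}$ as $x\to\infty$. This classical expansion defines the constant $b$. Let $\gamma$ be Euler's constant.

**Theorem 1.** *As $\varepsilon\to0$,*
$$v_\varepsilon=2-\frac{\pi^2}{\Lambda^2}+\frac{6\pi^2\log\Lambda}{\Lambda^3}+\frac{2\pi^2(2b+\gamma-2\log\pi)}{\Lambda^3}+o(\Lambda^{-3}).$$

To describe ancestry we use neutral markers. Fix $d\ge1$ and a point $p_0$ of the simplex $\Delta$ of probability vectors in $\mathbb R^d$. At time $0$, split the stationary wave into types by setting $u^j_0=p_0^ju_0$.

The type densities $u^1,\dots,u^d$ are continuous and nonnegative, with sum $u$. Writing $\langle f,g\rangle=\int fg$, we require that for test functions $g$,
$$\mathcal M^j_t(g)=\langle g,u^j_t\rangle-\langle g,u^j_0\rangle-\int_0^t\langle g''+(1-u_s)g,\,u_s^j\rangle\,ds$$
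are continuous martingales with
$$d[\mathcal M^j(g),\mathcal M^l(h)]=\varepsilon^2\langle gh,\ \mathbf 1_{j=l}u^j-u^ju^l\rangle\,dt .$$
For $d=2$ this is the tracer system constructed by Durrett and Fan [10]. Our result applies to any solution.

The limit process $(\mathcal X,\mathcal P)$ on $\mathbb R\times\Delta$ starts at $(0,p_0)$ and has generator
$$\mathcal G_0F(x,p)=\int_0^1\Big[\sum_jp^jF\big(x-\log(1-r),\,(1-r)p+r\mathbf e_j\big)-F(x,p)+\log(1-r)\,\partial_xF(x,p)\Big]\frac{dr}{r^2}.$$
At rate $r^{-2}dr$, one individual replaces a fraction $r$ of the population and the front jumps by $-\log(1-r)$. Thus $\mathcal P$ is the Bolthausen–Sznitman Fleming–Viot process [4], and $\mathcal X$ is the compensated sum of the jumps.

**Theorem 2.** *For the stationary wave, put*
$$m_t=\sup\{x:u_t(x)=\tfrac12\},\qquad \rho^j_t=\frac{u^j_t(m_t)}{u_t(m_t)},\qquad T=\frac{\Lambda^3}{2\pi^2}.$$
*As $\varepsilon\to0$, the process $(m_{sT}-m_0-v_\varepsilon sT,\ \rho_{sT})_{s\ge0}$ converges in finite-dimensional distributions to $(\mathcal X_s,\mathcal P_s)_{s\ge0}$.*

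For $n\ge2$, the $n$th cumulant of $\mathcal X_1$ is $\int_0^1(-\log(1-r))^nr^{-2}dr=n!\,\zeta(n)$. These are the values in prediction 2.

The moment $\mathbb E\prod_{l\le n}\rho^{j_l}_{sT}$ is the probability that $n$ individuals sampled at the front carry the labels $j_1,\dots,j_n$. By Theorem 2 and the duality in [4], its limit is obtained by running the Bolthausen–Sznitman coalescent for time $s$ and labelling the blocks independently according to $p_0$. This is prediction 3 in its forward-in-time form.

Theorem 1 concerns the true speed, with $t\to\infty$ taken first. Theorem 2 is a limit in law on the scale $T$. We do not prove the formulas for the higher cumulants with $t\to\infty$ taken first.

### 1.4 Method

In [13], following Neveu, a travelling wave $\Phi$ gives a multiplicative martingale $e^{-\langle\Phi,X_t\rangle}$ for super-Brownian motion. Below the critical speed there is no monotone wave on the line, but there is one on a half-line [12]. We use all translates of this half-line wave at once. This gives an exact formula for $v_\varepsilon$ (Section 3).

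A deterministic parabolic estimate bounds the terms of that formula, which already proves prediction 1 (Section 4). Local equilibrium then identifies their limits (Section 5).

Testing a noisy front against a survival probability also underlies Hallatschek's tuned models [11]. Sine-weighted functionals are central in [3]. Asymptotics related to Lemma 1 appear in [2, 9, 15].

Throughout, $\varepsilon$ is small and $c,C>0$ are constants independent of $\varepsilon$.

## 2. The half-line wave

Set
$$N=\frac2{\varepsilon^2},\qquad L=\Lambda+3\log\Lambda+b-2\log\pi,$$
$$\omega=\frac\pi L,\qquad\lambda=\sqrt{1-\omega^2},\qquad S(x)=\frac{\sin\omega x}{\omega}.$$
The function $G=e^xU$ satisfies $G''=e^xU^2$, so
$$G(y)=y+b+\int_y^\infty(x-y)e^xU(x)^2\,dx.\tag{2}$$

**Lemma 1.** *There is a continuous function $\varphi$, zero on $(-\infty,0]$ and strictly increasing to $1$ on $[0,\infty)$, such that*
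$$\varphi''-2\lambda\varphi'+\varphi-\varphi^2=N^{-1}\beta\,\delta_0,\qquad\beta:=N\varphi'(0+).\tag{3}$$
*It has the following properties.*

*(a) $\varphi(1-\varphi)\le3\varphi'$ on $(0,\infty)$.*

*(b) $\varphi(L+x)\to U(-b-x)$ locally uniformly, and $\beta\sim2\pi^2/L^3\sim1/T$.*

*(c) Let $\chi_1(x)=\beta e^{\lambda x}S(x)\mathbf 1_{[0,L]}(x)$. Then $\chi_1\le N\varphi$ everywhere, and $N\varphi\le(1+Ce^{(x-L)/2})\chi_1$ on $[0,L-1]$.*

*Proof.* Let $U_\lambda$ solve $U_\lambda''+2\lambda U_\lambda'+U_\lambda(1-U_\lambda)=0$ along the branch of the unstable manifold of $1$ on which $U_\lambda<1$. Put $P=-U_\lambda'$.

Near $-\infty$ we have $P>U_\lambda(1-U_\lambda)/3$, because the unstable eigenvalue is $\sqrt{1+\lambda^2}-\lambda>1/3$. At a point of equality with $0<U_\lambda<1$, the difference of the two sides would have derivative
$$P\big(3-2\lambda+(1-2U_\lambda)/3\big)>0.$$
So the inequality persists up to the first zero $L_*$ of $U_\lambda$. This zero is finite because the origin is a focus.

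Normalize by $U_\lambda(0)=U(0)$. By continuous dependence, $U_\lambda\to U$ in $C^1_{\rm loc}$ and $L_*\to\infty$. Define $\varphi(x)=U_\lambda(L_*-x)$ for $x\ge0$. Then (3) and (a) hold.

The function $G_\lambda(z)=e^{\lambda z}U_\lambda(z)$ solves $G_\lambda''+\omega^2G_\lambda=q$, where $q=U_\lambda G_\lambda$. On $[0,L_*]$, the inequality for $P$ gives $U_\lambda\le Ce^{-cz}$, and Gronwall's lemma then gives $G_\lambda\le C(1+z)$. Hence $0\le q(z)\le Ce^{-z/2}$ for all $z\le L_*$. With $a=-G_\lambda'(L_*)>0$,
$$G_\lambda(z)=aS(L_*-z)+\int_z^{L_*}S(z'-z)\,q(z')\,dz'.\tag{4}$$

Evaluate (4) and its derivative at $z=0$. Dominated convergence and (2) give
$$aS(L_*)\to b,\qquad -a\cos(\omega L_*)\to1.$$
So $a\to1$ and $L_*=nL-b+o(1)$ for an odd positive integer $n$. If $n\ge3$, then (4) gives $G_\lambda(L_*-3L/2)=-a/\omega+O(1)<0$, which is impossible. Thus $L_*=L-b+o(1)$ and $\varphi'(0+)=ae^{-\lambda L_*}\sim e^{b-L}$. This proves (b).

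For $z=L_*-x$ with $0\le x\le L$, the integral in (4) lies between $0$ and $C\min(x,1)e^{(x-L)/2}$. Since $S(x)\ge c\min(x,1)$ on $[0,L-1]$, this proves (c). ∎

## 3. An exact formula for the speed

From now on $u$ is the stationary wave, **viewed in the frame moving at speed $2\lambda$**, and likewise for the $u^j$. This replaces $\partial_x^2$ by $\partial_x^2+2\lambda\partial_x$ in the equations. Every translation-invariant functional of $u_t$ is a stationary process.

Write $\varphi_y=\varphi(\cdot-y)$. Suppressing the time index, define
$$Z(y)=N\langle\varphi_y,u\rangle,\qquad H(y)=e^{-Z(y)},$$
$$Q(y)=N\langle\varphi_y(1-\varphi_y),u^2\rangle,\qquad V(y)=N\langle\varphi_y^2,u(1-u)\rangle .$$
Since $u$ is continuous and its right edge is locally bounded, mollification and localization allow us to use $\varphi_y$ as a test function. By (3),
$$dZ=(V-Q+\beta u(y))\,dt+d\mathcal M,\qquad d[\mathcal M]=2V\,dt.$$
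In Itô's formula for $H$, the terms in $V$ cancel:
$$dH=H\,(Q-\beta u(y))\,dt-H\,d\mathcal M.\tag{5}$$

The function $Z$ is continuous, strictly decreasing on $(-\infty,R(u)]$, and zero afterwards. Since $N\varphi(L)\ge1$,
$$Z(y)\ge\int_y^\infty u-L.\tag{6}$$
So $H$ is a distribution function with a finite mean, which we call $Y$.

To bound the drift in (5), put
$$B(y)=Q(y)+\beta u(y),\qquad J(y)=N\langle\varphi_y,u^2\rangle+\beta\int_y^\infty u,\qquad\Theta=\sup_y\frac{J(y)}{\beta(1+Z(y))^2}.$$
By (6), $J\le C(1+Z)$. Hence $\Theta\le CL^3$ always. Moreover, for $a>0$,
$$\int_y^\infty B\le3J(y),\qquad\int_{\mathbb R}H^aB\,dy\le C_a\,\beta\,\Theta.\tag{7}$$
The first bound follows from Lemma 1(a) and Fubini's theorem. The second follows from the first, because
$$\int H^aB\,dy=\int_0^\infty ae^{-aK}\int_{\{Z\le K\}}B\,dy\,dK.$$

**Lemma 2.** *We have $\mathbb E\int u(1-u)\,dx=v_\varepsilon\le2$, and*
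$$v_\varepsilon=2\lambda+\mathbb E\int_{\mathbb R}H(y)\big(\beta u(y)-Q(y)\big)\,dy.\tag{8}$$

*Proof.* Let $I_t=\int(u_t-\mathbf 1_{x<0})\,dx$ and $A_t=\int_0^t\!\int u(1-u)$. Then $I_t-I_0+2\lambda t-A_t$ is a continuous local martingale with bracket $\varepsilon^2A_t$. It is therefore almost surely $o(A_t)+O(1)$.

By Birkhoff's theorem, $A_t/t$ converges almost surely to some $\alpha\in[0,\infty]$ with $\mathbb E\alpha=\mathbb E\int u(1-u)$. Hence $I_t/t\to\alpha-2\lambda$. But $R(u_t)-I_t$ is stationary and $R(u_t)/t\to v_\varepsilon-2\lambda$. So $\alpha=v_\varepsilon$ almost surely.

By (6), $Z(y)\ge I-y-L$, and so $I-L-1\le Y\le R(u)$. Thus $Y_t/t\to v_\varepsilon-2\lambda$ almost surely.

Now integrate (5) in $y$, using $Y=\int(\mathbf 1_{y>0}-H)\,dy$. The stochastic Fubini theorem applies after stopping when an edge of the interface leaves $[-n,n]$. We find that
$$Y_t-Y_0-\int_0^t\!\int H(\beta u-Q)\,dy\,ds$$
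is a continuous local martingale. The inner integral is stationary, and it is bounded by (7). So by Birkhoff's theorem this local martingale, divided by $t$, converges almost surely.

A continuous local martingale either converges or vanishes at arbitrarily large times. The limit is therefore $0$, and taking expectations gives (8). ∎

## 4. The main a priori estimate

We first remove the noise, at the cost of an error $\nu:=N^{-1/3}=e^{-L/3+O(\log L)}$.

**Lemma 3.** *Each of the following holds with probability at least $1-N^{-1}$.*

*(i) For a given $t\ge L^3$, there is a function $\tilde u$ on $[t-L^3,t]\times\mathbb R$ such that*
$$|\tilde u-u|\le\nu,\qquad\partial_t\tilde u=\tilde u_{xx}+2\lambda\tilde u_x+u(1-u).$$

*(ii) For a given $t\ge2L^2$, there are functions $\tilde u^j$ on $[t-2L^2,t]\times[-L,L]$ such that*
$$|\tilde u^j-u^j|\le\nu,\qquad\partial_t\tilde u^j=\tilde u^j_{xx}+2\lambda\tilde u^j_x+u^j(1-u).$$

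*Proof.* (i) Let $\eta$ be the stochastic convolution of the noise with the semigroup of $\partial_x^2+2\lambda\partial_x$, started at time $t-L^3$. Put $\tilde u=u-\eta$ and $\sigma=u(1-u)\le1$. For a deterministic kernel $k$, the Burkholder–Davis–Gundy inequality and Lemma 2 give
$$\int\mathbb E\Big|\iint k(r,x-z)\sqrt{\sigma}\,W(dr\,dz)\Big|^{12}dx\le C\|k\|_2^{10}\iiint k(r,x-z)^2\,\mathbb E\sigma(r,z)\,dr\,dz\,dx\le C\|k\|_2^{12}.$$

The kernel of a value of $\eta$ has $\|k\|_2^2\le C\varepsilon^2L^{3/2}$. The kernel of an increment by a space-time vector $h$ with $|h|\le1$ has $\|k\|_2^2\le C\varepsilon^2|h|^{1/2}$. Apply the embedding $W^{1/5,12}\subset L^\infty$ on unit squares, and sum over the squares. This gives
$$\mathbb E\sup|\eta|^{12}\le CN^{-6}L^{12}.$$
Markov's inequality proves (i).

(ii) Argue in the same way, integrating only over $|x|\le L$ and using $u^j(1-u^j)\le1$. ∎

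These functions are bounded and solve heat equations with bounded sources. At distance at least $1$ from the parabolic boundary they are therefore Lipschitz in $x$ and Hölder in $t$, uniformly in $\varepsilon$.

Put $\ell=L/12$. The next proposition says that the present value of $Z(y)$ controls $u$ near $y$. The reason is that mass passing through $y+\ell$ diffuses to both sides, and $Z(y)$ records the part that goes to the right.

**Proposition 4.** *For each $t\ge0$, the following holds with probability at least $1-N^{-1}$. For every $y$ with $K:=1+Z_t(y)\le L^3$:*

*(a) $u_s(y+x)\le CK(1+x)e^{-\lambda x}$ for $0\le x\le\ell/2$ and $(t-L^2)_+\le s\le t$;*

*(b) the supremum and the integral of $u_t$ over $[y+\ell/2,\infty)$ are at most $e^{-cL}$.*

*On this event $\Theta_t\le C$. Consequently $\mathbb E\Theta^2\le C$.*

*Proof.* The statement is translation invariant, so by stationarity we may assume $t\ge L^3$. We work on the event of Lemma 3(i) and translate $(t,y)$ to $(0,0)$.

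By Lemma 1(c), $N\varphi(\ell/2)\ge e^{cL}$. This gives the integral bound in (b). The Lipschitz bound on $\tilde u$ then gives the supremum bound, with a smaller $c$.

For (a), put $w=e^{\lambda x}(\tilde u+\nu)$. For $x\le3\ell=L/4$ we have $0\le w-e^{\lambda x}u\le1/L$, and
$$\partial_tw=w_{xx}+(\omega^2-u)w-(1-u)(w-e^{\lambda x}u).\tag{9}$$

*Step 1: the interval $[\ell,3\ell]$.* Let
$$\kappa=\Big(\frac{\pi}{2\ell}\Big)^2=36\omega^2,\qquad\tau=\frac{\ell}{3\kappa}\le L^3-1,\qquad A(s)=\int_\ell^{3\ell}\sin\Big(\frac{\pi(x-\ell)}{2\ell}\Big)w(s,x)\,dx.$$
On $[\ell,3\ell]$ we have $N\varphi\ge cL^{-2}e^{\lambda x}$. Hence $A(0)\le CKL^2$.

Let $s\in[-\tau,0]$. If $u_s>\omega^2$ somewhere in $[\ell,3\ell]$, the Lipschitz bound gives $A(s)\ge cL^{-7}e^{\lambda\ell}>e^{\ell/2}$. So whenever $A(s)\le e^{\ell/2}$, we have $u_s\le\omega^2$ on this interval. In that case (9) and two integrations by parts give
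$$A'(s)\ge-\kappa A(s)+\frac\pi{2\ell}\,w(s,\ell)-1 .$$
If $A\le e^{\ell/2}$ throughout $[s,0]$, it follows that
$$e^{\kappa s}A(s)+\frac\pi{2\ell}\int_s^0e^{\kappa r}w(r,\ell)\,dr\le A(0)+\kappa^{-1}\le CKL^2.$$
In particular $A(s)\le CL^5e^{\ell/3}<e^{\ell/2}$. By continuity, the estimate extends back to $s=-\tau$. Thus
$$\int_{-\tau}^0e^{\kappa r}w(r,\ell)\,dr\le CKL^3.\tag{10}$$

*Step 2: the interval $[0,\ell]$.* Here $\partial_tw\le w_{xx}+\omega^2w$, with $w(\cdot,0)\le2$ and $w(-\tau,\cdot)\le2e^\ell$. The first Dirichlet eigenvalue of $[0,\ell]$ is $4\kappa$. For $x\le\ell/2$, the parabolic Poisson kernel of the endpoint $\ell$ at time lag $r$ is at most $Cx\ell^{-3}e^{-4\kappa r}$, by scaling from the unit interval.

The maximum principle therefore gives, for $-L^2\le s\le0$ and $0\le x\le\ell/2$,
$$w(s,x)\le2\cos\omega x+Ce^{\ell-(4\kappa-\omega^2)\tau}+\frac{Cx}{L^3}\int_{-\tau}^se^{-(4\kappa-\omega^2)(s-r)}w(r,\ell)\,dr.$$
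The middle term tends to $0$, since $(4\kappa-\omega^2)\tau>1.3\,\ell$. The last term is at most $CKx$, by (10) and $\kappa L^2\le C$. This proves (a).

If $K\le L^3$, then (a), (b) and Lemma 1(c) give $J(y)\le C\beta K^2$. If $K>L^3$, then $J(y)\le CK\le C\beta K^2$ in any case. So $\Theta\le C$ on our event. Off it we use $\Theta\le CL^3$, and obtain $\mathbb E\Theta^2\le C+CL^6/N\le C$. ∎

Together, (7), (8) and Proposition 4 give
$$v_\varepsilon=2\sqrt{1-\pi^2/L^2}+O(L^{-3}).$$
This already proves prediction 1.

## 5. Local equilibrium

Define $X_t$ by $Z_t(X_t)=1$. We translate the initial condition so that $X_0=0$. Put
$$Z^j(y)=N\langle\varphi_y,u^j\rangle,\qquad p^j_t=Z^j_t(X_t).$$
Then $p_t\in\Delta$, and at $t=0$ it equals the given $p_0$. For $k\ge1$ let
$$\chi_k(x)=\beta e^{\lambda x}\,\frac{\sin k\omega x}{k\omega}\,\mathbf 1_{[0,L]}(x),\qquad a^j_k(y)=\langle\chi_k(\cdot-y),u^j\rangle.$$
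Since $|\chi_k|\le\chi_1\le N\varphi$, we have $|a_k^j|\le Z$.

**Lemma 5.** *At every time $t\ge0$, and for every $j$ and every $k\ge2$,*
$$\mathbb E\int H^2V\,dy\le C\beta,\qquad\mathbb E\int H^3(a^j_k)^2\,dy\le C/L .$$

*Proof.* By (5), the drift of $H(1-H)$ is at most $HB-2H^2V$. Let $\Omega_n=\{\int H_0(1-H_0)\,dy\le n\}$. These events increase to an event of probability one. Taking expectations on $\Omega_n$ and integrating in $y$,
$$2\,\mathbb E\Big[\mathbf 1_{\Omega_n}\frac1t\int_0^t\!\int H^2V\,dy\,ds\Big]\le\frac nt+\mathbb E\int HB\,dy\le\frac nt+C\beta .$$
Let $t\to\infty$, using Birkhoff's theorem and Fatou's lemma, and then let $n\to\infty$. This gives the first bound.

Next observe that
$$Q(y)+V(y)\ge N\langle\varphi_y^2(1-\varphi_y),u\rangle\ge cN\int_{y+L-1}^{y+L}u,\tag{11}$$
by Lemma 1(b). Since $H$ is nondecreasing, it follows that
$$\int H(y)^2Nu(y+L)\,dy\le C\int H^2(Q+V)\,dy.$$
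So $\Sigma(y):=V(y)+B(y)+Nu(y+L)$ satisfies $\mathbb E\int H^2\Sigma\,dy\le C\beta$.

In the sense of distributions,
$$\chi_k''-2\lambda\chi_k'+\chi_k=-(k^2-1)\omega^2\chi_k+\beta\delta_0-(-1)^k\beta e^{\lambda L}\delta_L,$$
and $\beta e^{\lambda L}\le CN$. Also $1-\varphi\ge c$ on $[0,L]$, so $|\langle\chi_k(\cdot-y),uu^j\rangle|\le CQ(y)$. Hence $a=a^j_k(y)$ has drift
$$-(k^2-1)\omega^2a+O(\Sigma).$$
Its bracket has density $O(\Sigma)$, by the first inequality in (11). The drift and the bracket density of $Z$ are also $O(\Sigma)$.

By Itô's formula and $|a|\le Z$, the drift of $e^{-3Z}a^2$ is at most $-6\omega^2e^{-3Z}a^2+CH^2\Sigma$. For $\Psi_t=\int H^3a^2\,dy$, which is almost surely finite, this gives
$$\mathbb E[\Psi_t\mid\mathcal F_0]\le e^{-6\omega^2t}\Psi_0+\Upsilon_t,\qquad\Upsilon_t\ge0,\quad\mathbb E\Upsilon_t\le C\beta/\omega^2\le C/L.\tag{12}$$

First apply (12) with $u$ in place of $u^j$. Then $\Psi$ is stationary, so
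$$\mathbb E[\Psi_0\wedge n]\le\mathbb E\big[(e^{-6\omega^2t}\Psi_0)\wedge n\big]+C/L.$$
Letting $t\to\infty$ and then $n\to\infty$ gives $\mathbb E\Psi_0\le C/L$. Since $u^j_0=p_0^ju_0$, the same bound holds for $u^j$ at time $0$. Then (12) gives it for all $t$. ∎

In Lemmas 6–8, convergence is in probability. By the subsequence criterion, we may argue pathwise in the proofs. That is, we may assume that the integrals in Lemma 5 tend to zero almost surely, and that the events of probability $1-o(1)$ that we use hold eventually. For a fixed outcome we may also pass to a subsequence along which $p_t$ converges. We denote its limit by $p$.

**Lemma 6 (the leading edge).** *For any deterministic times $t=t(\varepsilon)\ge0$,*
$$Z^j_t(X_t+y)-p^j_te^{-y}\to0\quad\text{locally uniformly in }y,$$
*and*
$$\omega e^{\lambda\theta/\omega}u^j_t(X_t+\theta/\omega)-p^j_t\sin\theta\to0\quad\text{as distributions in }\theta\in(0,\pi).$$

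*Proof.* Translate so that $X_t=0$. The function $V$ is nonincreasing and $H\ge e^{-1}$ on $[0,1]$. Hence $V(1)\le e^2\int H^2V\to0$. By Proposition 4(b) and Lemma 1(b), it follows that
$$N\int_{L-M}^\infty u\to0\quad\text{for every fixed }M.$$
Also $N\varphi\to0$ locally uniformly. So for $y$ in a fixed compact set, only $x\in[M,L-M]$ contributes to $Z^j(y)$ and $a^j_k(y)$, up to $o(1)$.

On this range $S(x)\ge2M/\pi$. For large $M$, the definition of $\chi_k$ and Lemma 1(c) therefore give
$$\chi_k(x-y)=e^{-\lambda y}\chi_k(x)+O(M^{-1})\chi_1(x),\qquad N\varphi(x-y)=\big(e^{-\lambda y}+O(M^{-1})\big)\chi_1(x).$$
Since $\langle\chi_1,u\rangle\le1$ and $M$ is arbitrary, we obtain, locally uniformly in $y$,
$$a^j_k(y)=e^{-y}a^j_k(0)+o(1),\qquad Z^j(y)=e^{-y}a^j_1(0)+o(1).$$
This gives the first claim, and $a^j_1(0)\to p^j$. Together with Lemma 5, it also gives $a_k^j(0)\to0$ for $k\ge2$.

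Let $\mu^j$ be the image of the measure $\chi_1u^j\,dx$ under $x\mapsto\theta=\omega x$. It has mass at most $1$, and
$$\int\frac{\sin k\theta}{k\sin\theta}\,d\mu^j=a_k^j(0).$$
These integrands span the polynomials in $\cos\theta$. Hence $\mu^j\to\frac2\pi p^j\sin^2\theta\,d\theta$ weakly on $[0,\pi]$. Since $\beta\sim2\omega^3/\pi$, the second claim follows. ∎

**Tightness.** The function $f_t(y)=\mathbb EH_t(y)$ is nondecreasing. By (5), (7) and Proposition 4, $\|f_t-f_0\|_{L^1}\le C\beta t$. Hence for $t\le sT$,
$$1-f_t(2M)\le1-f_0(M)+Cs/M,\qquad f_t(-2M)\le f_0(-M)+Cs/M .$$
By Lemma 6, $f_0(y)\to\exp(-e^{-y})$. Since $H_t(X_t)=e^{-1}$, Markov's inequality gives, for every fixed $s$,
$$\lim_{M\to\infty}\ \limsup_{\varepsilon\to0}\ \sup_{t\le sT}\mathbb P(|X_t|>M)=0.\tag{13}$$

**Lemma 7 (the bulk).** *Fix $s\ge0$ and let $t=sT$. Then $u^j_t(X_t+x)-p^j_tU(x)\to0$ locally uniformly in $x$.*

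*Proof.* The case $s=0$ follows from the case $s=1$, by stationarity of $u$ and $u_0^j=p_0^ju_0$. So let $s>0$. By (13) we may assume $|X_t|\le L/2$, so that Lemma 3(ii) applies near $X_t$. Translate $(t,X_t)$ to $(0,0)$, and write $r\le0$ for time.

*Step 1: the slope.* Let $w=e^{\lambda x}\tilde u^j$ on the rectangle $[-L^2,0]\times[0,\ell/2]$. By Proposition 4(a) with $K=2$,
$$|w|\le C(1+x),\qquad|\partial_rw-w_{xx}-\omega^2w|\le e^{\lambda x}(\nu+u^2)\le Ce^{-x/2}.$$
Let $h$ solve $\partial_rh=h_{xx}+\omega^2h$ on this rectangle, with $h=0$ at $x=0$ and $h=w$ on the rest of the parabolic boundary. Comparison with the barrier $C(2\cos\omega x-e^{-x/2})$ gives $|w-h|\le C$.

The rescaled function $\hat h(r,\theta)=\omega h(r/\omega^2,\theta/\omega)$ is uniformly bounded on $[-\pi^2,0]\times[0,\pi/24]$. It solves $\partial_r\hat h=\hat h_{\theta\theta}+\hat h$ and vanishes at $\theta=0$. By odd reflection and interior estimates, it is uniformly bounded in $C^2([-1,0]\times[0,\pi/48])$.

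Lemma 6 now shows that $\hat h(0,\theta)\to p^j\sin\theta$ in $C^1[0,\pi/48]$. Since $h_x(r,x)=\hat h_\theta(\omega^2r,\omega x)$, it follows that $h(r,x)\to p^jx$ locally uniformly on $(-\infty,0]\times[0,\infty)$.

*Step 2: the limit equation.* Along a subsequence, the $\tilde u^j$ converge locally uniformly on $(-\infty,0]\times\mathbb R$. The limits $u^j_\infty$ are nonnegative, their sum $u_\infty$ is at most $1$, and
$$\partial_ru^j_\infty=(\partial_x^2+2\partial_x)u^j_\infty+u^j_\infty(1-u_\infty).$$
By Step 1, $|e^xu^j_\infty-p^jx|\le C$ for all $r\le0$ and $x\ge0$.

*Step 3: identification.* The function $g=u_\infty/U-1$ is bounded, satisfies $|g|\le C/x$ for $x\ge1$, and solves
$$\partial_rg=g_{xx}+2(G'/G)\,g_x-u_\infty g .$$
Here $0\le G'/G\le1$, because $G$ is convex, $G(-\infty)=0$ and $U'<0$. So the diffusion with generator $\partial_x^2+2(G'/G)\partial_x$ almost surely reaches every level above its starting point.

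The Feynman–Kac formula, stopped at a large level $M$, gives $|g(r,x)|\le C/M$. Hence $g=0$, that is, $u_\infty=U$. The function $u^j_\infty/U-p^j$ then solves the same equation without the last term, and vanishes for the same reason. ∎

**Lemma 8 (the drift).** *Fix $s\ge0$. At time $sT$, locally uniformly in $y$,*
$$\frac N\beta\langle\varphi_{X+y},uu^j\rangle-u^j(X+y)+p^j(y+b)e^{-y}\to0,\qquad\frac N\beta\langle\varphi_{X+y}^2,u^2\rangle\to0 .$$

*Proof.* Translate so that $X=0$. By Proposition 4(b) and Lemma 6, the region $x\ge\ell/2$ contributes at most $e^{-cL}Z(y)/\beta\to0$ to either integral.

On $x\le\ell/2$, Lemma 1(c) gives $N\varphi(x-y)/\beta\to(x-y)_+e^{x-y}$, while $\varphi(x-y)\to0$ uniformly. Proposition 4(a) provides domination. This gives the second limit. By Lemma 7 and (2), it also gives
$$\frac N\beta\langle\varphi_y,uu^j\rangle-u^j(y)\to p^j\Big(\int_y^\infty(x-y)e^{x-y}U(x)^2\,dx-U(y)\Big)=-p^j(y+b)e^{-y}.\qquad∎$$

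## 6. Proof of Theorem 1

We evaluate (8) at time $T$, translated so that $X_T=0$. Apply Lemmas 6 and 8 with $d=1$. For each $M$, in probability,
$$\frac1\beta\int_{-M}^MH(\beta u-Q)\,dy\to\int_{-M}^M(y+b)\,e^{-y}\exp(-e^{-y})\,dy .$$
As $M\to\infty$ the right side tends to $b+\gamma$, since the Gumbel law has mean $\gamma$.

The tails are controlled by (7). On the event of Proposition 4,
$$\frac1\beta\int_{-\infty}^{-M}HB\le Ce^{-Z(-M)/2},\qquad\frac1\beta\int_M^\infty HB\le\frac{3J(M)}\beta\le CM^2e^{-M}+o(1),$$
and $Z(-M)\to e^M$ in probability. Hence $\beta^{-1}\int H(\beta u-Q)\,dy\to b+\gamma$ in probability.

This random variable is bounded in absolute value by $C\Theta$, which is bounded in $L^2$. So its expectation converges too, and
$$v_\varepsilon=2\lambda+\beta\,(b+\gamma+o(1)).\tag{14}$$
Now substitute $2\lambda=2-\pi^2L^{-2}+O(L^{-4})$, $\beta\sim2\pi^2L^{-3}$ and $L=\Lambda+3\log\Lambda+b-2\log\pi$. This gives Theorem 1. ∎

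## 7. Proof of Theorem 2

Let $\Xi_s=(X_{sT},p_{sT})$ and $\mathcal G=\mathcal G_0+(b+\gamma)\partial_x$. Call a function $F\in C_b^2(\mathbb R\times\Delta)$ *admissible* if, for all $0\le s<s'$,
$$\mathbb E\Big[F(\Xi_{s'})-F(\Xi_s)-\int_s^{s'}\mathcal GF(\Xi_r)\,dr\ \Big|\ \mathcal F_{sT}\Big]\to0\quad\text{in }L^1.\tag{15}$$

**Step 1: exponential functions.** For $\mathbf y\in\mathbb R^d$, let
$$F_{\mathbf y}(x,p)=\exp\Big(-\sum_jp^je^{x-y_j}\Big).$$
We show that $F_{\mathbf y}$ is admissible.

For $a>0$, integration by parts and Dirichlet's formula for $\gamma$ give
$$\int_0^\infty\big(e^{-az}-1+a\log(1+z)\big)\frac{dz}{z^2}=a\int_0^\infty\Big(\frac1{1+z}-e^{-az}\Big)\frac{dz}z=a(\log a+\gamma).$$
Substituting $z=r/(1-r)$ in the definition of $\mathcal G_0$, we obtain
$$\mathcal GF_{\mathbf y}=F_{\mathbf y}\sum_jp^je^{x-y_j}(x-y_j-b).\tag{16}$$

Now let $H(\mathbf y)=\exp(-\sum_jZ^j(y_j))$. By (3) and Itô's formula, its drift is $H(\mathbf y)D(\mathbf y)$, where
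$$D(\mathbf y)=\sum_j\Big(N\langle\varphi_{y_j},uu^j\rangle-\beta u^j(y_j)\Big)-N\int\Big(\sum_j\varphi_{y_j}u^j\Big)^2dx.$$
Lemmas 6 and 8, together with (13), (16) and $\beta T\to1$, show that for each $s\ge0$, in probability,
$$H_{sT}(\mathbf y)-F_{\mathbf y}(\Xi_s)\to0,\qquad T\,H_{sT}(\mathbf y)D_{sT}(\mathbf y)-\mathcal GF_{\mathbf y}(\Xi_s)\to0.\tag{17}$$

It remains to check uniform integrability. Let $y_-$ and $y_+$ be the smallest and largest of the $y_j$. Then
$$H(\mathbf y)\le e^{-Z(y_+)},\qquad|D(\mathbf y)|\le2J(y_-)+d\beta.$$
For fixed $h\ge0$, Lemma 1(b) and (c) give $\varphi(x+h)\le C_h\varphi(x)$ for $x\ge1$, and $N\varphi(1+h)\le1$. Hence $1+Z(y_-)\le C_{\mathbf y}(1+Z(y_+))$. It follows that
$$|T\,H(\mathbf y)D(\mathbf y)|\le C_{\mathbf y}(1+\Theta),$$
which is bounded in $L^2$ uniformly in time. So (17) holds in $L^1$ and may be integrated in $s$. This proves (15) for $F_{\mathbf y}$.

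**Step 2: Fourier modes times polynomials.** By Taylor's formula, the bracketed expression in $\mathcal G_0F$ is at most $C\|F\|_{C^2}\log^2(1-r)$ in absolute value. This bound is integrable against $r^{-2}dr$.

Suppose $F_n$ is bounded in $C_b^2$ and converges to $F$ in $C^2_{\rm loc}$. Then $\mathcal GF_n\to\mathcal GF$ boundedly and locally uniformly. By (13), the linear space of admissible functions is closed under such limits.

Let $\mathbf n$ be a multi-index with $|\mathbf n|\ge1$. Differentiate $F_{\mathbf y}$ in the parameters $e^{-y_j}$, and then set all of them equal to $\theta>0$. This shows that
$$p^{\mathbf n}(\theta e^x)^{|\mathbf n|}\exp(-\theta e^x)$$
is admissible. For real $\xi$, integrating against $\theta^{-i\xi-1}d\theta$ over $(0,\infty)$ gives $\Gamma(|\mathbf n|-i\xi)\,e^{i\xi x}p^{\mathbf n}$. The gamma factor is nonzero, and $\sum_jp^j=1$. So $e^{i\xi x}P(p)$ is admissible for every polynomial $P$.

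**Step 3: finite-dimensional distributions.** For fixed $\xi$ and $n$, the space $\{e^{i\xi x}P(p):\deg P\le n\}$ is finite-dimensional and invariant under $\mathcal G$. Apply (15) to a basis and use Gronwall's lemma. For every $F$ in this space,
$$\mathbb E[F(\Xi_{s'})\mid\mathcal F_{sT}]-\big(e^{(s'-s)\mathcal G}F\big)(\Xi_s)\to0\quad\text{in }L^1 .$$
The process $(\mathcal X_s+(b+\gamma)s,\mathcal P_s)$ satisfies the same relation exactly, and it has the same initial value $(0,p_0)$.

Functions of the form $e^{i\xi x}P(p)$ are closed under products. By induction on the number of times, all expectations $\mathbb E\prod_lF_l(\Xi_{s_l})$ of such functions converge to the corresponding expectations for this process. These expectations determine the joint law, and (13) gives tightness. Hence $\Xi$ converges in finite-dimensional distributions to $(\mathcal X_s+(b+\gamma)s,\mathcal P_s)_{s\ge0}$.

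**Step 4: the front.** Recall that $m_t$ is measured in the original frame. By Lemma 7 and Proposition 4, for each $s\ge0$, in probability,
$$m_{sT}-2\lambda sT-X_{sT}\to U^{-1}(1/2),\qquad\rho_{sT}-p_{sT}\to0.$$
By (14), $(v_\varepsilon-2\lambda)T\to b+\gamma$. Centring at $v_\varepsilon sT$ therefore removes the drift $(b+\gamma)s$, and Theorem 2 follows. ∎
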